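\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cl}{cl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}

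\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{step}{Step}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\title[Deformation invariance of minimality]{Deformation invariance of minimality in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a smooth projective family over a connected Noetherian scheme, the canonical divisor is nef either on every fibre or on none. We also prove that the nef cone is constant in smooth families of Fano varieties. This extends Wi\'sniewski's theorems from the complex numbers to positive and mixed characteristic, with no restriction on the dimension or on the residue characteristics. Both results come from a statement about extremal rays which holds for all log smooth families.
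\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth projective variety $X$ is called \emph{minimal} if its canonical divisor $K_X$ is nef. Minimal varieties and Fano varieties are the basic objects of birational classification. To study their moduli or their reductions modulo $p$, one needs to know how nefness varies in a family.

For an arbitrary divisor it varies badly. Nefness is not preserved by specialisation, as one sees when a quadric surface degenerates to the Hirzebruch surface $\mathbb{F}_2$. It is not an open condition either. Lesieutre showed this for $\R$-divisors over the complex numbers \cite{Les14}, and Langer found a nef line bundle in characteristic zero whose reduction modulo almost every prime is not nef \cite{Lan15}.

Adjoint divisors are much more rigid. Wi\'sniewski proved that their nef thresholds are constant in smooth projective families of complex varieties, and deduced that the nef cone of a complex Fano manifold does not change under deformation \cite{Wis91,Wis09}. The invariance of nefness of $K_X$ was recently extended to smooth K\"ahler morphisms by Li, Liu, and Rao \cite{LLR26}. In positive and mixed characteristic, results were available in low dimension. The case of surfaces rests on the lifting of $(-1)$-curves \cite[Section 9]{KU85}, and Tanaka proved the rigidity of the Kleiman--Mori cone for Fano threefolds \cite[Section 3]{Tan26}.

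In this article we solve the problem in all dimensions and over an arbitrary Noetherian base.

\begin{theoremIntro}[Theorem \ref{thm:adjoint}]\label{intro:minimal}
Let $\cX \to S$ be a smooth projective morphism to a connected Noetherian scheme. If the canonical divisor of one fibre is nef, then the canonical divisor of every fibre is nef.
\end{theoremIntro}

\noindent Thus a minimal variety over a number field stays minimal at every prime where it has a smooth projective model. In particular, it stays minimal at all but finitely many primes (Corollary \ref{cor:reduction}).

We prove Theorem \ref{intro:minimal} in the following logarithmic form. The coefficients of the boundary may be any real numbers in $[0,1]$.

\begin{theoremIntro}[Theorem \ref{thm:adjoint}]\label{intro:adjoint}
Let $(\cX,\Delta)$ be a projective log smooth pair over a connected Noetherian scheme $S$. Let $A$ be an $\R$-line bundle on $\cX$ which is nef on every fibre. If $K_{\cX/S}+\Delta+A$ is nef on one fibre, then it is nef on every fibre.
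\end{theoremIntro}

For Fano varieties, Gounelas and Javanpeykar showed that the Picard rank is constant in families of any characteristic \cite{GJ18}. We obtain the same statement for the nef cone, and hence for the cone of curves.

\begin{theoremIntro}[Theorem \ref{thm:Fano}]\label{intro:Fano}
Let $\cX$ be a smooth projective scheme over a complete discrete valuation ring with algebraically closed residue field. Assume that the closed fibre $X$ is a Fano variety, and let $X_{\overline\eta}$ be the geometric generic fibre. Then specialisation identifies $\Nef(X_{\overline\eta})$ with $\Nef(X)$.
\end{theoremIntro}

\begin{remark}
Smoothness is essential, already over the complex numbers. Totaro constructed families of $\Q$-factorial terminal Fano varieties in which the nef cone jumps \cite{Tot12}.
\end{remark}

The next two subsections state the results on which these theorems depend.

\subsection{Extremal rays of the closed fibre}

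Over a discrete valuation ring, a divisor which is nef on the generic fibre can be negative on some extremal rays of the closed fibre. We show that the log canonical divisor is non-negative on all such rays.

\begin{theoremIntro}[Theorem \ref{thm:log-rays}]\label{intro:rays}
Let $(\cX,\Delta)$ be a projective log smooth pair over a complete discrete valuation ring $V$ with algebraically closed residue field, and let $X$ be the closed fibre. Let $R$ be an extremal ray of $\NE(X)$ such that $(K_{\cX/V}+\Delta)\cdot R<0$. Then $L\cdot R\geq 0$ for every $\R$-line bundle $L$ on $\cX$ which is nef on the generic fibre.
\end{theoremIntro}

\noindent We do not assume that the two fibres have the same Picard rank.

\subsection{Hard Lefschetz on the self-product}

The overall strategy for $\Delta=0$ is due to Wi\'sniewski. If a rational curve in $R$ cannot leave the closed fibre, then it has more deformations inside that fibre than expected. Wi\'sniewski turns this into a lower bound for the fibres of the contraction of $R$, and the bound contradicts the hard Lefschetz theorem. The contraction is supplied by the base point free theorem, whose classical proof uses vanishing theorems that fail in characteristic $p$.

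Our argument needs no contraction. We apply hard Lefschetz on $X\times X$ to the \emph{difference} of the two pullbacks of a line bundle, and to the cycle of pairs of points joined by a rational curve in the family. The outcome is the following bound.

\begin{theoremIntro}[Theorem \ref{thm:bound}]\label{intro:bound}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field. Let $f\colon \bP^1\to X$ be the normalisation of a rational curve $C$ of minimal degree in an extremal ray of $\NE(X)$. Assume that some line bundle $H$ with $H\cdot C=0$ satisfies the hard Lefschetz theorem in $\ell$-adic cohomology. Then
\[
\dim_{[f]}\Hom(\bP^1,X)\leq n+1.
\]
\end{theoremIntro}

\noindent The line bundle $H$ need not be nef. This freedom lets us treat every extremal ray separately and use real coefficients. In the K\"ahler setting, Chen, Rao, and Wang also avoid contractions when proving the local stability of nefness of $K_X$; they work with rational curves of least area \cite[Theorem 4.1]{CRW26}.

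\subsection{Further directions}

We mention two questions which this article does not settle.

\subsubsection*{Non-projective families}
Our proof uses a line bundle which is ample on both fibres. We do not know whether Theorem \ref{intro:minimal} holds in positive or mixed characteristic for smooth proper morphisms whose fibres are projective.

\subsubsection*{Lifting extremal curves}
Theorem \ref{intro:rays} is a numerical statement. It does not say that a given rational curve of minimal degree in $R$ deforms to the generic fibre.

\medskip
\noindent{\bf Overview.}
Section \ref{s:prelim} collects the results that we quote, chiefly Mori's theory of rational curves and Deligne's hard Lefschetz theorem. Theorem \ref{intro:bound} is proved in Section \ref{s:Lefschetz} and Theorem \ref{intro:rays} in Section \ref{s:rays}. Section \ref{s:nef} contains the proofs of Theorems \ref{intro:minimal}, \ref{intro:adjoint}, and \ref{intro:Fano}. The Appendix gives examples which illustrate the hypotheses.

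\section{Preliminaries}\label{s:prelim}

\subsection{Notation}\label{ss:notation}

\begin{enumerate}
\item A \emph{variety} is an integral separated scheme of finite type over a field. A \emph{Fano variety} is a smooth projective variety with ample anticanonical divisor.

\item An \emph{$\R$-line bundle} on a scheme $Y$ is an element of $\Pic(Y)\otimes_{\Z}\R$. We write line bundles additively.

\item Let $Y$ be a projective scheme over an algebraically closed field. We denote by $N^1(Y)$ the real vector space of $\R$-line bundles modulo numerical equivalence, and by $\Nef(Y)$ the nef cone. The dual cone $\NE(Y)$ is the closure of the cone of effective $1$-cycles. By Kleiman's criterion, the ample classes form the interior of $\Nef(Y)$.

\item Over an arbitrary field, nefness and ampleness are tested over the algebraic closure. Both are invariant under field extensions.

\item \label{it:log-smooth} Let $S$ be a Noetherian scheme. A \emph{projective log smooth pair} $(\cX,\Delta)$ over $S$ consists of a smooth projective morphism $\cX\to S$ and a formal sum $\Delta=\sum_{i=1}^r a_i\cD_i$ with $a_i\in[0,1]$. Here the $\cD_i$ are effective Cartier divisors such that, for every nonempty $I\subseteq\{1,\dots,r\}$, the scheme $\bigcap_{i\in I}\cD_i$ is either empty or smooth over $S$ of codimension $|I|$ in each fibre. We allow $\Delta=0$.

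\item For a scheme $\cX$ over a discrete valuation ring, we write $X$, $X_\eta$, and $X_{\overline\eta}$ for the closed, the generic, and the geometric generic fibre.
\end{enumerate}

Most of our arguments take place over the following base.

\begin{setting}\label{setting:trait}
Let $V$ be a complete discrete valuation ring whose residue field $k$ is algebraically closed. Let $\cX$ be a smooth projective $V$-scheme, and fix an ample line bundle $B$ on $\cX$.
\end{setting}

\noindent The Stein factorisation of $\cX\to\Spec V$ is finite \'etale over $V$, and $V$ is strictly henselian. Hence every connected component of $\cX$ has geometrically connected fibres.

\begin{lemma}\label{lem:reduction}
Let $\cX\to S$ be a smooth projective morphism to a connected Noetherian scheme, and let $L$ be an $\R$-line bundle on $\cX$. Assume the following for every morphism $\Spec V\to S$ with $V$ as in Setting \ref{setting:trait}: if $L$ is nef on the generic fibre of $\cX\times_S\Spec V$, then it is nef on the closed fibre.

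Then $L$ is nef either on every fibre of $\cX\to S$ or on none.
\end{lemma}

\begin{proof}
Over $V$, nefness on the closed fibre always implies nefness on the generic fibre. Indeed, the closure of a curve in the generic fibre is flat over $V$, so it specialises to an effective $1$-cycle of the same $L$-degree. By assumption, nefness on the two fibres is therefore equivalent.

Let $s\neq t$ be points of $S$ with $s\in\overline{\{t\}}$. There is a morphism from the spectrum of a discrete valuation ring which sends the generic point to $t$ and the closed point to $s$ \cite[II, 7.1.9]{EGA}. After enlarging this ring, we may assume that it is complete with algebraically closed residue field \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. Thus the set of points of $S$ over which $L$ is nef is stable under specialisation and generisation. Since $S$ is Noetherian and connected, this set is empty or equal to $S$.
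\end{proof}

\subsection{Cones of curves}\label{ss:cones}

Let $Y$ be a projective scheme over an algebraically closed field. A ray $R\subseteq\NE(Y)$ is \emph{extremal} if $z,z'\in\NE(Y)$ and $z+z'\in R$ imply $z,z'\in R$.

An ample line bundle is positive on $\NE(Y)\setminus\{0\}$, and the classes in $\NE(Y)$ of degree at most a given constant form a compact set. By Minkowski's theorem on compact convex sets, every element of $\NE(Y)$ is a finite sum of elements of extremal rays. In particular, an $\R$-line bundle which is not nef is negative on some extremal ray.

The next lemma is standard. We include the proof because the ray is not assumed to contain the class of a curve.

\begin{lemma}\label{lem:ray-in-divisor}
Let $\iota\colon D\hookrightarrow Y$ be an effective Cartier divisor, and let $R$ be an extremal ray of $\NE(Y)$ with $D\cdot R<0$. Then $R=\iota_*R'$ for some extremal ray $R'$ of $\NE(D)$.
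\end{lemma}

\begin{proof}
Write a generator $z$ of $R$ as a limit of classes of effective real $1$-cycles $z_m$. Decompose $z_m=\iota_*x_m+y_m$, where $x_m$ is an effective cycle on $D$, and $y_m$ is an effective cycle with no component contained in $D$. The degrees of $x_m$ and $y_m$ with respect to an ample line bundle on $Y$ are bounded. After passing to a subsequence, their classes converge to some $x\in\NE(D)$ and $y\in\NE(Y)$.

We have $z=\iota_*x+y$ and $D\cdot y\geq 0$. Since $R$ is extremal, $y$ lies in $R$, and so $y=0$. Now write $x$ as a sum of generators of extremal rays of $\NE(D)$. The image of each summand lies in $R$ by extremality, and it is nonzero because it has positive degree. The ray of any summand can be taken as $R'$.
\end{proof}

\subsection{Rational curves}

We use four results on rational curves, all valid in any characteristic. In the first three, $X$ is a smooth projective variety over an algebraically closed field.

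\begin{theorem}[{\cite{Mor82}, \cite[III.1.2]{Kol96}}]\label{thm:cone}
Every extremal ray $R$ of $\NE(X)$ with $K_X\cdot R<0$ is spanned by the class of a rational curve.
\end{theorem}

\begin{theorem}[{Bend-and-break, \cite{Mor79}, \cite[Proposition 3.2]{Deb01}}]\label{thm:bend}
Let $g\colon\bP^1\to X$ be a non-constant morphism. Assume that the scheme of morphisms which agree with $g$ at $0$ and $\infty$ has dimension at least two at $[g]$. Then $g_*[\bP^1]$ is numerically equivalent to a sum of at least two rational curves, counted with multiplicity.
\end{theorem}

\begin{definition}\label{def:minimal}
Let $R$ be an extremal ray of $\NE(X)$. A rational curve $C\subseteq X$ is \emph{of minimal degree in $R$} if its class lies in $R$ and its degree with respect to an ample line bundle is the least among such rational curves.
\end{definition}

Such a curve $C$ is not numerically equivalent to a sum of at least two rational curves, counted with multiplicity. Indeed, each summand would lie in $R$ and have smaller degree. In other words, the deformations of $C$ form an \emph{unsplit} family. The general theory of these families gives the following.

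\begin{theorem}[{\cite[II.2.11--II.2.15 and IV.2.1]{Kol96}}]\label{thm:unsplit}
Let $C\subseteq X$ be a rational curve which is not numerically equivalent to a sum of at least two rational curves. Let $M$ be an irreducible component of $\Hom(\bP^1,X)$ containing the normalisation of $C$. Then there exist a normal proper variety $T$, a $\bP^1$-bundle $q\colon U\to T$, and a morphism $u\colon U\to X$ such that
\begin{enumerate}
\item $\dim T=\dim M-3$, and
\item up to automorphisms of $\bP^1$, the restrictions of $u$ to the fibres of $q$ are the morphisms parametrised by $M$.
\end{enumerate}
\end{theorem}

\noindent Here a $\bP^1$-bundle is a smooth proper morphism whose geometric fibres are projective lines. The variety $T$ is the component of $\mathrm{RatCurves}^n(X)$ over which the normalisation of $M$ is a principal $\Aut(\bP^1)$-bundle. It is proper because a limit of its members in the Chow variety is a sum of rational curves numerically equivalent to $C$, and hence a single reduced rational curve.

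The fourth result is the relative form of Mori's dimension estimate.

\begin{theorem}[{\cite{Mor79}, \cite[II.1.7]{Kol96}}]\label{thm:estimate}
In Setting \ref{setting:trait}, assume that $\cX$ has pure relative dimension $n$. Let $f\colon\bP^1_k\to X$ be a morphism, and set $\cH:=\Hom_V(\bP^1_V,\cX)$. Then
\[
\dim\cO_{\cH,[f]}\geq\chi(\bP^1_k,f^*T_X)+\dim V=-\deg f^*K_X+n+1.
\]
\end{theorem}

\noindent This holds because the completion of $\cO_{\cH,[f]}$ is a quotient of a power series ring over $V$ in $h^0(f^*T_X)$ variables by at most $h^1(f^*T_X)$ equations.

\subsection{Lefschetz line bundles}

Let $k$ be an algebraically closed field. We fix a prime $\ell$ invertible in $k$ and an isomorphism $\Q_\ell(1)\cong\Q_\ell$. For a smooth projective variety $Y$ over $k$, we write $H^i(Y):=H^i_{\text{\'et}}(Y,\Q_\ell)$. The cycle class map is denoted by $\cl$. For its compatibility with intersection products, and for the K\"unneth formula, see \cite[Chapter VI]{Mil80}.

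\begin{definition}
Let $Y$ be a smooth projective variety of dimension $n$ over $k$. A line bundle $H$ on $Y$ is \emph{Lefschetz} if the map
\[
c_1(H)^j\cup(-)\colon H^{n-j}(Y)\to H^{n+j}(Y)
\]
is bijective for every $j\geq 0$.
\end{definition}

\begin{lemma}\label{lem:specialise}
In Setting \ref{setting:trait}, assume that $\cX$ is connected. Let $H$ be a line bundle on $\cX$ which is ample on $X_\eta$. Then $H|_X$ is Lefschetz.
\end{lemma}

\begin{proof}
By Deligne's hard Lefschetz theorem \cite[Th\'eor\`eme 4.1.1]{Del80}, an ample line bundle on a smooth projective variety over an algebraically closed field is Lefschetz. This applies to $H|_{X_{\overline\eta}}$. By smooth and proper base change \cite[VI.2 and VI.4]{Mil80}, the restriction maps
\[
H^*(X)\longleftarrow H^*_{\text{\'et}}(\cX,\Q_\ell)\longrightarrow H^*(X_{\overline\eta})
\]
are isomorphisms of graded rings. They send $c_1(H)$ to the first Chern classes of the two restrictions of $H$, and the lemma follows.
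\end{proof}

\section{Lefschetz line bundles and extremal curves}\label{s:Lefschetz}

In this section, $X$ is a smooth projective variety of dimension $n$ over an algebraically closed field, and $p_1,p_2\colon X\times X\to X$ are the projections.

\subsection{Introduction}

Suppose for a moment that $H$ is the pullback of an ample line bundle by a morphism $\varphi\colon X\to Y$. Over the complex numbers, $H$ is Lefschetz exactly when $\varphi$ is semismall \cite{dCM02}, that is, when
\[
\dim(X\times_YX)\leq n.
\]
We need only the easy direction, namely that the Lefschetz property implies this inequality. It can be derived from the single fact that $p_1^*H$ and $p_2^*H$ agree on $X\times_YX$.

Now let $U\to T$ be a proper family of rational curves on which $H$ has degree zero. The two pullbacks of $H$ also agree on $U\times_TU$. Hence $U\times_TU$ can take the place of $X\times_YX$, whether or not $\varphi$ exists.

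\subsection{Cycles on the self-product}

\begin{lemma}\label{lem:difference}
Let $H$ be a Lefschetz line bundle on $X$, and set $\delta:=c_1(p_1^*H-p_2^*H)$. Then
\[
\delta\cup(-)\colon H^i(X\times X)\to H^{i+2}(X\times X)
\]
is injective for every $i<2n$.
\end{lemma}

\begin{proof}
Let $E$ be the operator $c_1(H)\cup(-)$ on $H^*(X)$, and let $\Theta$ act on $H^i(X)$ as multiplication by $i-n$. Since $H$ is Lefschetz, the primitive decomposition provides an operator $\Lambda$ with
\[
[\Theta,E]=2E,\qquad[\Theta,\Lambda]=-2\Lambda,\qquad[E,\Lambda]=\Theta.
\]
The triple $(-E,\Theta,-\Lambda)$ satisfies the same relations. We thus have two representations of $\mathfrak{sl}_2(\Q_\ell)$ on $H^*(X)$.

Their tensor product is a representation on $H^*(X)\otimes H^*(X)=H^*(X\times X)$. Its raising operator is $E\otimes1-1\otimes E$, which is the cup product with $\delta$. The subspace $H^i(X\times X)$ has weight $i-2n$. In a finite-dimensional representation of $\mathfrak{sl}_2$ over a field of characteristic zero, the raising operator is injective on every space of negative weight.
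\end{proof}

\begin{proposition}\label{prop:correspondence}
Let $H$ be a Lefschetz line bundle on $X$. Let $Z$ be a proper variety, and let $e=(e_1,e_2)\colon Z\to X\times X$ be a morphism which is generically finite onto its image. If $e_1^*H\cong e_2^*H$, then $\dim Z\leq n$.
\end{proposition}

\begin{proof}
The cycle $e_*[Z]$ is a positive multiple of $[e(Z)]$. Its degree with respect to an ample line bundle is positive, so the class
\[
\gamma:=\cl(e_*[Z])\in H^{4n-2\dim Z}(X\times X)
\]
is nonzero. The projection formula in the Chow group of $X\times X$ gives
\[
c_1(p_1^*H-p_2^*H)\cap e_*[Z]=e_*\bigl(c_1(e_1^*H-e_2^*H)\cap[Z]\bigr)=0.
\]
Hence $\delta\cup\gamma=0$. By Lemma \ref{lem:difference}, we have $4n-2\dim Z\geq 2n$.
\end{proof}

\noindent The morphism $e$ may be inseparable. Its degree only enters as a nonzero scalar in $\Q_\ell$.

\subsection{The dimension bound}

\begin{theorem}\label{thm:bound}
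Let $R$ be an extremal ray of $\NE(X)$, let $C$ be a rational curve of minimal degree in $R$, and let $f\colon\bP^1\to X$ be its normalisation. Assume that there is a Lefschetz line bundle $H$ on $X$ with $H\cdot C=0$. Then
\[
\dim_{[f]}\Hom(\bP^1,X)\leq n+1.
\]
\end{theorem}

\begin{proof}
Let $M$ be an irreducible component of $\Hom(\bP^1,X)$ containing $[f]$. The degree of a line bundle is constant in a connected family of morphisms, so $g_*[\bP^1]$ is numerically equivalent to $C$ for every $[g]\in M$.

Take $q\colon U\to T$ and $u\colon U\to X$ as in Theorem \ref{thm:unsplit}. Set
\[
Z:=U\times_TU,\qquad e:=(u\circ\mathrm{pr}_1,\,u\circ\mathrm{pr}_2)\colon Z\to X\times X.
\]
The morphism $Z\to T$ is smooth and proper with geometrically connected fibres of dimension two. Hence $Z$ is a proper variety, and
\begin{equation}\label{eq:dimZ}
\dim Z=\dim T+2=\dim M-1.
\end{equation}
We verify the two hypotheses of Proposition \ref{prop:correspondence}.

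\setcounter{step}{0}
\begin{step}
The morphism $e$ is generically finite onto its image.
\end{step}

Consider the evaluation map
\[
\mathrm{ev}\colon M\to X\times X,\qquad[g]\mapsto(g(0),g(\infty)).
\]
If one of its fibres had dimension at least two, then $C$ would be numerically equivalent to a sum of at least two rational curves, by Theorem \ref{thm:bend}. This is impossible because $C$ has minimal degree in $R$. So the image of $\mathrm{ev}$ has dimension at least $\dim M-1$.

By Theorem \ref{thm:unsplit}(2), this image is contained in $e(Z)$. In view of \eqref{eq:dimZ}, we get $\dim e(Z)=\dim Z$.

\begin{step}
We have $e_1^*H\cong e_2^*H$.
\end{step}

The line bundle $u^*H$ has degree $H\cdot C=0$ on every fibre of $q$. These fibres are projective lines, so $u^*H$ is trivial on each of them. By cohomology and base change, $N:=q_*u^*H$ is a line bundle on $T$ and $q^*N\cong u^*H$. Thus both $e_1^*H$ and $e_2^*H$ are isomorphic to the pullback of $N$ by $Z\to T$.

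\medskip
Proposition \ref{prop:correspondence} now gives $\dim Z\leq n$. By \eqref{eq:dimZ}, this means that $\dim M\leq n+1$.
\end{proof}

\section{Extremal rays in families}\label{s:rays}

In this section we prove Theorem \ref{intro:rays}. We first treat the case $\Delta=0$, and then obtain the general case by adjunction.

\subsection{The case without boundary}

\begin{theorem}\label{thm:rays}
In Setting \ref{setting:trait}, let $R$ be an extremal ray of $\NE(X)$ with $K_X\cdot R<0$. Let $L$ be an $\R$-line bundle on $\cX$ which is nef on $X_\eta$. Then $L\cdot R\geq0$.
\end{theorem}

\begin{proof}
The cone $\NE(X)$ is the product of the cones of the connected components of $X$, so $R$ is an extremal ray of one of them. Hence we may assume that $\cX$ is connected. Then $X$ is a smooth projective variety, and we set $n:=\dim X$.

By Theorem \ref{thm:cone}, there is a rational curve $C$ of minimal degree in $R$. Let $f\colon\bP^1_k\to X$ be its normalisation. Assume by contradiction that $L\cdot C<0$.

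\setcounter{step}{0}
\begin{step}
There is a line bundle $H$ on $\cX$ which is ample on $X_\eta$ and satisfies $H\cdot C=0$.
\end{step}

For $0<\epsilon\ll1$, the $\R$-line bundle $L+\epsilon B$ is ample on $X_\eta$ and negative on $C$. Write it as a real combination of finitely many line bundles on $\cX$. Both properties are open conditions on the coefficients. After approximating the coefficients by rational numbers and clearing denominators, we get a line bundle $L'$ on $\cX$ which is ample on $X_\eta$ and satisfies $L'\cdot C<0$. Set
\[
H:=(B\cdot C)\,L'+(-L'\cdot C)\,B.
\]
Both coefficients are positive integers, so $H$ is ample on $X_\eta$. Clearly $H\cdot C=0$.

\begin{step}
We have $\dim_{[f]}\Hom(\bP^1_k,X)\geq n+2$.
\end{step}

Let $\cH^\circ$ be the connected component of $\cH=\Hom_V(\bP^1_V,\cX)$ containing $[f]$. Degrees of line bundles are locally constant on $\cH$. Hence every geometric point $[g]$ of $\cH^\circ$ satisfies
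\[
\deg g^*B=B\cdot C>0\qquad\text{and}\qquad\deg g^*H=0.
\]
The first condition shows that $g$ is not constant. Since $H$ is ample on $X_\eta$, the second shows that $[g]$ does not lie over the generic point of $\Spec V$.

Thus $\cH^\circ$ has empty generic fibre, and a uniformiser $\varpi$ of $V$ is nilpotent in $\cO_{\cH,[f]}$. By Theorem \ref{thm:estimate},
\begin{align*}
\dim_{[f]}\Hom(\bP^1_k,X)&=\dim\cO_{\cH,[f]}/(\varpi)=\dim\cO_{\cH,[f]}\\
&\geq-K_X\cdot C+n+1\geq n+2.
\end{align*}

\begin{step}
We derive a contradiction.
\end{step}

By Lemma \ref{lem:specialise}, the line bundle $H|_X$ is Lefschetz. Since $H\cdot C=0$, Theorem \ref{thm:bound} gives $\dim_{[f]}\Hom(\bP^1_k,X)\leq n+1$. This contradicts Step 2.
\end{proof}

\subsection{The log smooth case}

\begin{theorem}\label{thm:log-rays}
In Setting \ref{setting:trait}, let $(\cX,\Delta)$ be a projective log smooth pair over $V$. Let $R$ be an extremal ray of $\NE(X)$ with $(K_{\cX/V}+\Delta)\cdot R<0$. Let $L$ be an $\R$-line bundle on $\cX$ which is nef on $X_\eta$. Then $L\cdot R\geq0$.
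\end{theorem}

\begin{proof}
We use induction on $\dim X$. If $\dim X=0$, then there are no extremal rays. Write $\Delta=\sum_{i=1}^ra_i\cD_i$, and let $z$ be a generator of $R$.

If $\cD_i\cdot z\geq0$ for every $i$, then
\[
K_X\cdot z\leq(K_{\cX/V}+\Delta)\cdot z<0,
\]
and we conclude by Theorem \ref{thm:rays}.

Otherwise we may assume that $\cD_1\cdot z<0$. Set
\[
\cY:=\cD_1,\qquad\Delta_{\cY}:=\sum_{i\geq2}a_i\,\cD_i|_{\cY}.
\]
By the definition in Subsection \ref{ss:notation}(\ref{it:log-smooth}), the pair $(\cY,\Delta_{\cY})$ is projective and log smooth over $V$. Let $\iota\colon Y\hookrightarrow X$ be its closed fibre. By Lemma \ref{lem:ray-in-divisor}, we have $z=\iota_*z'$ for a generator $z'$ of an extremal ray of $\NE(Y)$.

Since $a_1\leq1$, adjunction gives
\[
(K_{\cY/V}+\Delta_{\cY})\cdot z'=(K_{\cX/V}+\Delta)\cdot z+(1-a_1)\,\cD_1\cdot z<0.
\]
Moreover, $L|_{\cY}$ is nef on the generic fibre of $\cY$. The induction hypothesis shows that $L\cdot z=L|_{\cY}\cdot z'\geq0$.
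\end{proof}

\section{Nefness in families}\label{s:nef}

\subsection{Proof of Theorems \ref{intro:minimal} and \ref{intro:adjoint}}

Theorem \ref{intro:minimal} is the case $\Delta=0$ and $A=0$ of the next result.

\begin{theorem}\label{thm:adjoint}
Let $(\cX,\Delta)$ be a projective log smooth pair over a connected Noetherian scheme $S$. Let $A$ be an $\R$-line bundle on $\cX$ which is nef on every fibre. If $K_{\cX/S}+\Delta+A$ is nef on one fibre, then it is nef on every fibre.
\end{theorem}

\begin{proof}
Set $L:=K_{\cX/S}+\Delta+A$. Log smoothness and the nefness of $A$ on the fibres are preserved by base change. By Lemma \ref{lem:reduction}, it is enough to show the following in Setting \ref{setting:trait}: if $L$ is nef on $X_\eta$, then it is nef on $X$.

Suppose that $L$ is not nef on $X$. By Subsection \ref{ss:cones}, there is a generator $z$ of an extremal ray of $\NE(X)$ with $L\cdot z<0$. As $A$ is nef on $X$, we have
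\[
(K_{\cX/V}+\Delta)\cdot z=L\cdot z-A\cdot z<0.
\]
Theorem \ref{thm:log-rays} then gives $L\cdot z\geq0$, which is a contradiction.
\end{proof}

Applying this to the multiples of an ample divisor, we get the constancy of nef thresholds in every characteristic.

\begin{corollary}
Let $(\cX,\Delta)$ be a projective log smooth pair over a connected Noetherian scheme $S$. Let $A$ be an $\R$-line bundle which is ample on every fibre. Then the function
\[
s\longmapsto\inf\{t\geq0\mid K_{\cX/S}+\Delta+tA\text{ is nef on }\cX_s\}
\]
is constant on $S$. \qed
\end{corollary}

\begin{corollary}\label{cor:reduction}
Let $Y$ be a smooth projective variety over a field $F$ such that $K_Y$ is nef.
\begin{enumerate}
\item If $F$ is the fraction field of a discrete valuation ring, then the closed fibre of every smooth projective model of $Y$ has nef canonical divisor.
\item There exist a finitely generated subring $F_0\subseteq F$ and a smooth projective model of $Y$ over $F_0$ such that every fibre has nef canonical divisor.
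\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) is a special case of Theorem \ref{thm:adjoint}. For (2), spread $Y$ out to a smooth projective scheme over a finitely generated subring $F_0$. The scheme $\Spec F_0$ is connected, and the generic fibre has nef canonical divisor. So Theorem \ref{thm:adjoint} applies again.
\end{proof}

\subsection{Proof of Theorem \ref{intro:Fano}}

When the log canonical divisor is anti-ample, Theorem \ref{thm:log-rays} applies to every extremal ray.

\begin{proposition}\label{prop:log-Fano}
Let $(\cX,\Delta)$ be a projective log smooth pair over a connected Noetherian scheme $S$. Assume that $-(K_{\cX/S}+\Delta)$ is ample on every fibre. If an $\R$-line bundle $L$ on $\cX$ is nef on one fibre, then it is nef on every fibre.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reduction}, we may work in Setting \ref{setting:trait} and assume that $L$ is nef on $X_\eta$. Every extremal ray $R$ of $\NE(X)$ satisfies $(K_{\cX/V}+\Delta)\cdot R<0$. Hence $L\cdot R\geq0$ by Theorem \ref{thm:log-rays}, and $L$ is nef on $X$.
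\end{proof}

\begin{theorem}\label{thm:Fano}
In Setting \ref{setting:trait}, assume that $X$ is a Fano variety. Then the specialisation map
\[
\mathrm{sp}\colon N^1(X_{\overline\eta})\to N^1(X)
\]
is an isomorphism, and $\mathrm{sp}(\Nef(X_{\overline\eta}))=\Nef(X)$.
\end{theorem}

\begin{proof}
Ampleness is an open condition, so $X_{\overline\eta}$ is a Fano variety. After replacing $V$ by its normalisation in a finite extension of its fraction field, we may assume that $N^1(X_{\overline\eta})$ is spanned by line bundles on $X_\eta$. This does not change $X$. These line bundles extend to $\cX$ because $\cX$ is regular. Thus the first of the two restriction maps
\[
r_\eta\colon\Pic(\cX)\otimes\R\to N^1(X_{\overline\eta}),\qquad r_0\colon\Pic(\cX)\otimes\R\to N^1(X)
\]
is surjective. The specialisation map is characterised by $\mathrm{sp}\circ r_\eta=r_0$.

By Proposition \ref{prop:log-Fano}, we have
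\begin{equation}\label{eq:cones}
r_\eta^{-1}(\Nef(X_{\overline\eta}))=r_0^{-1}(\Nef(X)).
\end{equation}
A numerical class is zero exactly when both it and its negative are nef. So $r_\eta$ and $r_0$ have the same kernel, and $\mathrm{sp}$ is injective.

The geometric Picard rank is constant in a smooth proper family of rationally chain connected projective varieties over a connected base \cite[Theorem 1.1]{GJ18}. Fano varieties are rationally chain connected \cite[V.2.13]{Kol96}. Hence $\mathrm{sp}$ is bijective, and \eqref{eq:cones} shows that it identifies the nef cones.
\end{proof}

\section{Appendix}

The examples below are elementary and are not used in the proofs. The first shows that Theorem \ref{thm:rays} does not extend to rays with $K_X\cdot R=0$.

\begin{example}\label{ex:F2}
Let $\varpi$ be a uniformiser of $V$. Consider the extension
\[
0\to\cO_{\bP^1_V}(-1)\to\cE\to\cO_{\bP^1_V}(1)\to0
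\]
whose class is $\varpi$ times a generator of $H^1(\bP^1_V,\cO(-2))\cong V$. The bundle $\cE$ is trivial on the generic fibre and is isomorphic to $\cO(-1)\oplus\cO(1)$ on the closed fibre.

Let $\cY:=\bP(\cE)$ be the bundle of rank one quotients, with tautological line bundle $\xi$. Its generic fibre is $\bP^1\times\bP^1$, on which $\xi$ is nef. Its closed fibre is $Y=\mathbb{F}_2$. The negative section $C\subseteq Y$ spans an extremal ray, and we have $K_Y\cdot C=0$ and $\xi\cdot C=-1$.
\end{example}

The second example shows that Theorem \ref{thm:adjoint} needs an upper bound on the coefficients of $\Delta$.

\begin{example}
With the notation of Example \ref{ex:F2}, set $\cX:=\bP_{\cY}(\cO_{\cY}\oplus\xi)$. Let $\cD\cong\cY$ be the section with normal bundle $\xi$. On the generic fibre, $\cD$ is an effective divisor with nef normal bundle, and so it is nef. On the other hand, the curve $C\subseteq\cD$ satisfies $\cD\cdot C=-1$.

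Choose an ample line bundle $A$ such that $K_{\cX/V}+A$ is ample. Then $K_{\cX/V}+a\cD+A$ is nef on the generic fibre for all $a\geq0$, but it is negative on $C$ for $a\gg0$.
\end{example}

Finally, the bound in Theorem \ref{thm:bound} is attained.

\begin{example}
Let $X$ be the blowup of $\bP^2$ at a point, let $C$ be the exceptional curve, and let $H$ be the pullback of $\cO_{\bP^2}(1)$. Since $H^1(X)=H^3(X)=0$ and the self-intersection of $H$ is $1$, the line bundle $H$ is Lefschetz. We have $H\cdot C=0$, and $\Hom(\bP^1,X)$ has dimension $3=\dim X+1$ at a parametrisation of $C$.
\end{example}

\end{document}
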